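\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\calclayout

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cog}{cog}

\begin{document}

\title[Minimax eigenvalues of the $p$-Laplacian]
{Index dependence of the minimax eigenvalues of the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Krasnoselskii genus, the $\Z/2$ cohomological index and the cogenus each
define a sequence of Dirichlet eigenvalues of the $p$-Laplacian. We prove that
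for every $p\ne2$ and every $N\ge2$, any two of the three sequences differ on
some smooth bounded domain in $\R^N$. The difference is detected by KO theory
of a real projective space, and it can be made arbitrarily large. For the same
$p$ and $N$ we also find domains with arbitrarily many eigenvalues which belong
to none of the three sequences.
\end{abstract}

\maketitle

\section{Introduction}

Let $1<p<\infty$ and let $\Omega$ be a bounded open set in $\R^N$. An
eigenvalue of the $p$-Laplacian is a number $\lambda$ for which
$-\Delta_pu=\lambda|u|^{p-2}u$ has a non-zero solution in $W^{1,p}_0(\Omega)$,
that is, a critical value of
\[
R(u)=\|\nabla u\|_p^p/\|u\|_p^p\quad\text{on}\quad
M=\{u\in W^{1,p}_0(\Omega)\mid \|u\|_p=1\}.
\]
Eigenvalues are produced by a minimax formula in which an index takes the place
of dimension. For a space $Z$ with a free involution, the \emph{genus} $\gen Z$
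is the least $k$ for which there is an odd (that is, continuous and equivariant)
map $Z\to S^{k-1}$. The \emph{cogenus} $\cog Z$ is the supremum of those $k$ for
which there is an odd map $S^{k-1}\to Z$. The \emph{cohomological index}
$\ind Z$ is the least $k$ with $w^k=0$, where $w\in \check H^1(Z/\pm;\Z/2)$ is
the class of the double covering (\cite{fa-ra78}). If $\iota$ is one of these
three, then
\[
\lambda_k^\iota(\Omega):=\inf\{\max_AR\mid A\subset M
\text{ is compact and symmetric},\ \iota(A)\ge k\}
\]
is an unbounded sequence of eigenvalues. The genus gives the classical
Ljusternik--Schnirelmann sequence (\cite{ga-pe87}, \cite{szul88}). The cogenus
sequence was introduced by Dr\'abek and Robinson \cite{dr-ro99} and the
cohomological one by Perera (\cite{pere03}, \cite{pe-ag-or10}). One has
$\lambda_k^{\gen}\le\lambda_k^{\ind}\le\lambda_k^{\cog}$, and equality is known
when $k\le2$, $p=2$ or $N=1$. The following question is as old as the latter two
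sequences (see \cite{dr-ro99}, \cite{de-ma15}) and, to our knowledge, has been
open for every $p\ne2$ and $N\ge2$.

\medskip
\noindent
{\bf Coincidence problem for minimax eigenvalues.}
Does $\lambda_k^{\gen}(\Omega)=\lambda_k^{\ind}(\Omega)=\lambda_k^{\cog}(\Omega)$
hold for all $k$ and all bounded domains $\Omega$?

\medskip
A related question is whether minimax exhausts the spectrum. It does not for
graphs (\cite{amgh03}), nor for certain periodic and Neumann problems
(\cite{bi-ry08}, \cite{dr-ta10}). For the Dirichlet problem above, Bobkov
\cite{bobk26} recently found an eigenvalue outside the Ljusternik--Schnirelmann
sequence when $p>2$ is close to $2$ and $\Omega$ is a rectangle close to a
square.

In this paper we answer the coincidence problem in the negative for every
$p\ne2$ and every $N\ge 2$. For any $d\ge0$, each of the inequalities
$\lambda^{\gen}_{k+d}<\lambda^{\ind}_k$ and
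$\lambda^{\ind}_{k+d}<\lambda^{\cog}_k$ holds for some $k$ on some smooth bounded
domain (Theorem~\ref{main}). In the same range of $p$ and $N$ we obtain
eigenvalues outside all three sequences (Theorem~\ref{main2}).

The starting point is Masuda's counterexample \cite{masu} to cohomological
rigidity for real toric manifolds. It rests on the fact that a multiple of the
tautological line bundle over a real projective space can be invisible in the
$\Z/2$ cohomology of its projectivization, while it survives in KO theory and in
the $J$ group however many trivial summands are added. We show that for the same
reason the double coverings of his manifolds can have genus larger than their
index, and that this persists under suspension. Persistence is what we need.
Indeed, we prove that any compact manifold with a free involution occurs as a
sublevel set of $R$, up to odd maps in both directions, but only after a number
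of suspensions which we do not control (Theorem~\ref{real}).

That the three indices differ on abstract spaces is classical (see
\cite{co-fl60}, \cite{pf-st87}). The plan of imitating a finite network by a
domain is borrowed from Colin de Verdi\`ere's work \cite{coli87} on the linear
Laplacian.

\section{Cohomological index versus KO theory}

By a \emph{$\Z/2$-manifold} we mean a non-empty compact smooth manifold $X$,
possibly with boundary, with a smooth free involution. It embeds equivariantly in
a sphere $S^{n-1}$ with the antipodal involution, and it is an odd retract of a
symmetric open neighborhood there. Its $m$-fold suspension is
\[
\Sigma^mX:=X*S^{m-1}=\{(ax,y)\mid x\in X,\ a\ge0,\ y\in\R^m,\ a^2+|y|^2=1\}.
\]
The three indices do not decrease along odd maps, and $\cog\le\ind\le\gen$.
Moreover $\ind$ is subadditive on unions of closed sets and
$\ind\Sigma^mX=\ind X+m$ (see \cite[Chapter 2]{pe-ag-or10}).

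\begin{defi}
We say that $X$ has \emph{gap $d$} if $\gen\Sigma^mX\ge\ind\Sigma^mX+d$ for all
$m\ge0$.
\end{defi}

Let $\gamma$ be the tautological line bundle over $\R P^{a-1}$. As in
\cite{masu}, let $h(a)$ be the least $n\ge 0$ with $2^n\ge a$, and let $k(a)$ be
the number of integers $0<n<a$ congruent to $0,1,2$ or $4$ modulo $8$.

\begin{lemm}\label{ko}
If $b$ is divisible by $2^{h(a)}$ but not by $2^{k(a)}$, then the sphere bundle
$X=S(b\gamma)$ with the fiberwise antipodal involution has gap $1$. This applies
to $(a,b)=(10,16)$.
\end{lemm}

\begin{proof}
We have $H^*(X/\pm;\Z/2)=\Z/2[x,w]/(x^a,(x+w)^b)$. Since $2^{h(a)}$ divides $b$,
the second relation reads $w^b=0$. Hence $\ind\Sigma^mX=b+m$.

Suppose that there is an odd map $\Sigma^mX\to S^{b+m-1}$. Compose it with the
natural odd map $S(b\gamma\oplus m\1)\to\Sigma^mX$, where $\1$ is the trivial
line bundle. By Borsuk's theorem the composite has odd degree $\pm l$ on each
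fiber. Whenever two sphere bundles over a finite complex are related by a
fiberwise map of degree $\pm l$, their $l^e$-fold Whitney multiples are fiber
homotopy equivalent for some $e$ (\cite[Theorem 1.1]{adam63}). Thus
$J(l^eb(\gamma-\1))=0$. But $\gamma-\1$ has order $2^{k(a)}$ in
$\widetilde{KO}(\R P^{a-1})$ (\cite[Theorem 7.4]{adam62}) and $J$ is injective on
this group (\cite{adam65}). So $2^{k(a)}$ divides $b$, contrary to the
assumption. Finally, $h(10)=4$ and $k(10)=5$.
\end{proof}

Larger gaps come from the same comparison on lens spaces. The K theory argument
below is well known (see \cite{pf-st87}, \cite{crab22}).

\begin{lemm}\label{lens}
For $e\ge4$, the manifold $X=S(\C^e)/\{\pm1\}$ with the involution induced by
$\sqrt{-1}$ has gap $e-3$.
\end{lemm}

\begin{proof}
The class $w$ on $X/\pm=S(\C^e)/(\Z/4)$ lifts to a $\Z/4$ class, so
$w^2=Sq^1w=0$ and $\ind\Sigma^mX\le m+2$.

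Let $\Sigma^mX\to S^{k-1}$ be an odd map. Suspending once if $m$ is odd and then
enlarging the target if necessary, we get an odd map $\Sigma^{2u}X\to S^{2v-1}$
with $2v-2u\le k-m+1$. It yields a $\Z/4$-map $S(V)\to S(v\omega^2)$, where
$\omega$ is the standard character of $\Z/4$ and $V=e\omega\oplus u\omega^2$.
Therefore the Euler class $(1-\omega^2)^v$ vanishes in $K_{\Z/4}(S(V))$. The
kernel of $\Z[\omega]/(\omega^4-1)\to K_{\Z/4}(S(V))$ is generated by the Euler
class $(1-\omega)^e(1-\omega^2)^u$ of $V$ (\cite[\S2.7]{atiy67}). Putting
$\omega=\sqrt{-1}$, we see that $(1-\sqrt{-1})^e2^u$ divides $2^v$ in
$\Z[\sqrt{-1}]$. Hence $2v-2u\ge e$ and $k\ge m+e-1$.
\end{proof}

\begin{lemm}\label{dual}
If a closed $\Z/2$-manifold $X$ has gap $d$, then there is a $\Z/2$-manifold $X'$
such that $\ind\Sigma^mX'\ge\cog\Sigma^mX'+d$ for all $m\ge0$.
\end{lemm}

\begin{proof}
Embed $X$ in $S^{n-1}$ with positive codimension and let $X'$ be the complement
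of a symmetric open tubular neighborhood. Subadditivity gives
$\ind X+\ind X'\ge n$. Let $g\colon S^{j-1}\to\Sigma^mX'\subset S^{n+m-1}$ be odd.
Its image misses $X\times\{0\}$, so
\[
(ax,y)\mapsto a(x,0)+|y|\,g(y/|y|)
\]
is an odd map $\Sigma^jX\to\R^{n+m}\setminus\{0\}$. Hence $\ind X+j+d\le n+m$,
and so $j+d\le\ind X'+m$.
\end{proof}

\section{Finite dimensional model}

We set $p'=p/(p-1)$ and $\ph(t)=|t|^{p-2}t$ for a number or a vector $t$.

\begin{defi}
A \emph{network function} is a function
\[
Q(\tau)=\sum_{i=1}^\nu v_i|\tau_i|^{p'}+\sum_{(i,j)}c_{ij}\,\ph^{-1}(\tau_i)\,\tau_j
\qquad(v_i\in\R,\ c_{ij}>0),
\]
where $(i,j)$ runs over the arcs of a connected planar directed graph without
loops on $\{1,\dots,\nu\}$. We consider it on
$\Sp=\{\tau\in\R^\nu\mid\sum|\tau_i|^{p'}=1\}$.

An even continuous function $Q$ on $\Sp$ \emph{represents} $(Z_1,\dots,Z_s)$ at
levels $t_1>\dots>t_s$ if for some $\sigma>0$ there are odd maps
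\begin{equation}\label{rep}
Z_j\to\{Q\ge t_j+\sigma\},\qquad \{Q\ge t_j-\sigma\}\to Z_j\qquad(1\le j\le s).
\end{equation}
\end{defi}

This property survives small uniform perturbations of $Q$.

\begin{lemm}\label{circuit}
For finitely many non-zero linear forms $\ell_k$ on $\R^n$, there is an
$m\times(n+m)$ matrix $A$ with non-negative entries such that
\begin{enumerate}
\item $x=(z_1,\dots,z_n)$ and $y=Az$ together form linear coordinates on
$\R^{n+m}$;
\item on $\ker A$, each $\ell_k(x)$ is equal to one of the $z_i$;
\item the bipartite graph joining row $i$ to column $j$ when $A_{ij}>0$ is
connected and planar.
\end{enumerate}
\end{lemm}

\begin{proof}
We start with $z_1,\dots,z_n$ and introduce new variables one at a time. Each
comes with one equation, which says that the new variable plus a non-negative
combination of older ones is zero. These equations are the rows of $A$, so (1)
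holds.

We draw the graph downwards, keeping an ordered list of current variables on a
horizontal line. One equation multiplies a variable by a negative number, and two
multiply it by a positive number. So without any crossing we can replace a
current variable by one or two non-zero multiples of itself, and we can replace
two neighbors by their sum. These moves also interchange two neighbors, by the
usual crossover (cf.\ \cite{mcco81}):
\[
(z,z')\to(z,z,z',z')\to(z,z+z',z')\to(-z,z+z',z+z',-z')\to(z',z).
\]
Hence they produce any finite list of non-zero linear forms. Adding
$z_1+\dots+z_n$ to the list makes the graph connected.
\end{proof}

The next theorem is the only place where $p\ne2$ is used.

\begin{theo}\label{net}
Let $p\ne2$ and let $X_1\to\dots\to X_s$ be odd maps of $\Z/2$-manifolds. Then
some network function represents $(\Sigma^mX_1,\dots,\Sigma^mX_s)$ for some $m$.
\end{theo}

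\begin{proof}
Put $r=\min(p,p')$, so that $1<r<2$. Embed the $X_j$ disjointly in the sphere
$\|x\|_r=1$ of some $\R^n$, with disjoint symmetric open neighborhoods $U_j$
retracting oddly onto them. Take an even continuous function on this sphere which
is $s+1-j$ on $X_j$, at most $s+1-j$ on $U_j$, and $0$ outside the $U_j$. As $r$
is not an even integer, the functions $|\ell|^r$ with $\ell$ linear span a dense
subspace of the even continuous functions on the sphere (\cite{neym84}). So our
function is within $1/4$ of a finite sum $g=\sum v_k|\ell_k|^r$. Put
$t_j=s-j+\frac12$. Then $g>t_j$ on $X_j$, and $\{g\ge t_j\}$ lies in
$V_j=U_1\cup\dots\cup U_j$. There is an odd map $\pi_j\colon V_j\to X_j$.

Take $A$ from Lemma~\ref{circuit}, and a combination $P(z)$ of the $|z_i|^r$
which equals $g(x)$ when $y=0$. With Lagrange multipliers $\mu\in\R^m$ we set
\[
F(z,\mu)=P(z)+\langle\mu,Az\rangle.
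\]
Put $\tau=(z,\ph(\mu))$ if $r=p'$ and $\tau=(\ph(z),\mu)$ if $r=p$, where $\ph$
is applied to each component. In both cases $F$ is a network function of $\tau$,
and $\|x\|_r^r=\sum_{i\le n}|\tau_i|^{p'}$. Let $P_j=P-t_j\|x\|_r^r$ and
$F_j=P_j+\langle\mu,y\rangle$. We claim that $F_j$ represents $\Sigma^mX_j$ at
level $0$.

Regard a point of $\Sigma^mX_j$ as a point $z$ by means of the coordinates in
(1), and put $\mu=Cy$. Then $F_j=P_j+C|y|^2$, and $P_j>0$ where $y=0$. By
compactness $F_j>0$ at all these points when $C$ is large. Normalizing $\tau$
gives the first map in \eqref{rep}.

For the second, put $\mu'=\mu+C|z|^{r-2}y$, which is continuous since $r>1$.
Consider a point of $\Sp$ where $F_j\ge0$ and $\mu'=0$. There $z\ne0$ and
$P_j(z)\ge C|z|^{r-2}|y|^2$. On $|z|=1$ this inequality defines compact sets which
decrease to $\{y=0,\ P_j\ge0\}$ as $C\to\infty$. So for large $C$ it forces $x$
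into the open cone over $V_j$. Let $\delta(x)$ be the distance from $x$ to the
complement of that cone. The odd map
\[
(z,\mu)\mapsto\big(\delta(x)\,\pi_j(x/\|x\|_r),\ \mu'\big)
\]
has no zero on $\Sp\cap\{F_j\ge0\}$, hence none on $\Sp\cap\{F_j\ge-\sigma\}$ for
small $\sigma$. After normalization it takes values in $\Sigma^mX_j$. This proves
the claim.

The claim remains true for $F_j-t_jc^{-p'}\sum_{i>n}|\tau_i|^{p'}$, for all $j$,
if $c$ is large. Now substitute $c\tau_i$ for $\tau_i$ when $i>n$. This turns $F$
into a network function $Q$ and the perturbed $F_j$ into
$Q-t_j\sum_i|\tau_i|^{p'}$. By homogeneity a linear substitution does not affect
representation at level $0$, and the theorem follows.
\end{proof}

\section{Perforated walls}

In this section we compute the interaction of two regions across a finely
perforated wall. We put
\[
B(\xi,\zeta)=|\xi+\zeta|^p-|\xi|^p-p\,\ph(\xi)\cdot\zeta,\qquad
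\Phi_a(t)=\int_0^t(a+s)^{p-2}s\,ds.
\]
Both are non-negative and convex in the last variable. It is standard (see
\cite{di-et08}) that
\begin{equation}\label{B}
B(\xi,\zeta)\asymp(|\xi|+|\zeta|)^{p-2}|\zeta|^2\asymp\Phi_{|\xi|}(|\zeta|),\qquad
\Phi_a(2t)\le C\Phi_a(t),
\end{equation}
with constants depending only on $p$. In particular
$B(\xi,\zeta)\ge c|\zeta|^p-C$ when $\xi$ is bounded.

For an integer $L\ge1$ let $Y_L=(\R/\Z)\times(-L,L)$ and
$D=[0,\frac12]\times\{0\}$. Let $\mathcal W_L$ be the closure in $W^{1,p}(Y_L)$
of the Lipschitz functions vanishing near $D$, and write
$\bar w(t)=\int_0^1w(y_1,t)\,dy_1$. The trace and Poincar\'e inequalities give
$|\bar w(0)|\le C\int_{Y_1}|\nabla w|$. For $\alpha,\beta\in\R$ let $u_*$ be
$\ph^{-1}(\alpha)|y_2|$ on $y_2>0$ and $\ph^{-1}(\beta)|y_2|$ on $y_2<0$, and let
$\xi=\nabla u_*$.

\begin{defi}
We set
\[
F_L(w)=p(\alpha+\beta)\bar w(0)-\int_{Y_L}B(\xi,\nabla w),\qquad
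W_L(\alpha,\beta)=\max_{w\in\mathcal W_L}F_L(w).
\]
The $W_L$ are non-negative and decrease with $L$. Their limit is denoted by $W$.
\end{defi}

The function $W$ is even and homogeneous of degree $p'$. It is positive when
$\alpha+\beta\ne0$, as one sees by taking a small multiple of a function
supported in $Y_1$. Substituting $u=u_*+w$ gives
\begin{equation}\label{ML}
\begin{split}
W_L(\alpha,\beta)&+(p-1)L(|\alpha|^{p'}+|\beta|^{p'})\\
&=\max_{u\in\mathcal W_L}\Big(p\alpha\,\bar u(L)+p\beta\,\bar u(-L)
-\int_{Y_L}|\nabla u|^p\Big).
\end{split}
\end{equation}
The right hand side is convex in $(\alpha,\beta)$, so $W_L$ is continuous.

\begin{lemm}\label{decay}
There are $C$ and $0<\theta<1$, depending only on $p$, with the following
property. For $|\alpha|,|\beta|\le1$ and $L\ge2$, some $w\in\mathcal W_L$ is
constant on each boundary circle of $Y_L$ and satisfies
$\int B(\xi,\nabla w)\le C$ and $F_L(w)\ge W_L-C\theta^L$. Consequently
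$0\le W_L-W\le C\theta^L$ for such $\alpha,\beta$, and $W$ is continuous.
\end{lemm}

\begin{proof}
Let $w$ maximize $F_L$. From $F_L(w)\ge0$ we get
$\int_{Y_L}B(\xi,\nabla w)\le C\int_{Y_1}|\nabla w|$, and hence
$\int_{Y_L}B(\xi,\nabla w)\le C$. Let $T_k$ be the part of this integral over
$|y_2|>k$.

For $1\le k<L$ let $c_\pm$ be the mean of $w$ on the unit square
$k<\pm y_2<k+1$. On that square $|w(y)-c_\pm|\le C\int|\nabla w(z)||y-z|^{-1}dz$.
So Jensen's inequality and \eqref{B} give
$\int\Phi_a(|w-c_\pm|)\le C\int\Phi_a(|\nabla w|)$ there, uniformly in $a$. Let
$w_k$ be $w$ on $|y_2|\le k$ and $c_\pm$ on $\pm y_2\ge k+1$, interpolated by a
cut-off function linear in $y_2$. Then
\[
\int_{|y_2|>k}B(\xi,\nabla w_k)\le C(T_k-T_{k+1}).
\]
The left hand side is at least $T_k$ because $w$ is a maximizer. Hence
$T_{k+1}\le\theta T_k$ with $\theta=1-1/C$, and $w_{L-1}$ is the required
function. Extending it by constants shows $W_{L'}\ge W_L-C\theta^L$ for all
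$L'\ge L$.
\end{proof}

We have no formula for $W$, but its derivative on an axis suffices.

\begin{lemm}\label{deriv}
There is $c_*>0$ such that, uniformly for bounded $(\alpha,\beta)$,
\[
\lim_{\delta\downarrow0}\frac{W(\alpha,\delta\beta)-W(\alpha,0)}{\delta}
=c_*\,\ph^{-1}(\alpha)\,\beta.
\]
\end{lemm}

\begin{proof}
For $L\ge3$ let $U$ be the unique maximizer in \eqref{ML} for
$(\alpha,\beta)=(1,0)$, and put $s_L=\bar U(-L)$. It satisfies
\begin{equation}\label{EL}
\int_{Y_L}\ph(\nabla U)\cdot\nabla z=\bar z(L)\qquad(z\in\mathcal W_L),
\end{equation}
and $\int|\nabla U|^p\le CL$ by \eqref{ML}. Writing $u=U+z$, we see that the
right hand side of \eqref{ML} at $(1,\beta)$ exceeds its value at $(1,0)$ by
\[
p\beta s_L+\max_z\Big(p\beta\,\bar z(-L)-\int_{Y_L}B(\nabla U,\nabla z)\Big).
\]
We have $|\bar z(-L)|\le C\int_{Y_L}|\nabla z|$ with $C$ independent of $L$. Put
$\kappa=\min(2,p')>1$. For $|\beta|\le1$ and all vectors $\xi,\zeta$, \eqref{B}
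gives
\[
C|\beta||\zeta|-B(\xi,\zeta)\le C'|\beta|^\kappa(1+|\xi|^p).
\]
Indeed, $B\ge c|\zeta|^p$ if $p\ge2$ or $|\zeta|\ge|\xi|$, and
$B\ge c|\xi|^{p-2}|\zeta|^2$ otherwise. So the last maximum lies between $0$ and
$CL|\beta|^\kappa$. Together with Lemma~\ref{decay} this shows
\[
|W(1,\beta)-W(1,0)-ps_L\beta|\le C(\theta^L+L|\beta|^\kappa)\qquad(|\beta|\le1).
\]
Using this for $L$ and $L+1$ with $\beta=\theta^{L/2}$, we find that
$\sum|s_{L+1}-s_L|$ converges. Let $c_*=\lim ps_L$. Taking
$L=\lceil(\log|\beta|)^2\rceil$ we obtain $W(1,\beta)=W(1,0)+c_*\beta+o(\beta)$.
By homogeneity the asserted limit is uniform for $\alpha$ away from $0$. Near
$\alpha=0$ it follows from the bound
$|W(\alpha,\beta)-W(\alpha,0)|\le C(|\alpha|+|\beta|)^{p'-1}|\beta|$, which also
comes from homogeneity.

It remains to show $c_*>0$. By uniqueness $U=|U|$, and $U$ is $p$-harmonic on
$Y_L\setminus D$. In \eqref{EL} let $z$ rise linearly from $0$ on $y_2\le1$ to $1$
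on $y_2\ge2$. This gives $\int_{1<y_2<2}|\nabla U|^{p-1}\ge1$. By Caccioppoli's
inequality the maximum of $U$ on $\frac12\le y_2\le\frac52$ is bounded below
independently of $L$. Since $Y_3\setminus D$ is connected, Harnack's inequality
gives $U\ge c>0$ on $y_2=-1$, with $c$ independent of $L$. Replacing $U$ by
$\max(U,c)$ on $y_2<-1$ yields another maximizer, so $U\ge c$ there. Hence
$s_L\ge c$.
\end{proof}

We return to $\R^N$, $N\ge2$. For $f\in L^{p'}(\Omega)$ we set
\[
E_\Omega(f)=\max_{u\in W_0^{1,p}(\Omega)}\Big(p\int fu-\int|\nabla u|^p\Big).
\]
The maximizer $G_\Omega f$ solves $-\Delta_pu=f$. The map $G_\Omega$ is odd, and
it takes weakly convergent sequences in $L^{p'}$ to norm convergent sequences in
$W_0^{1,p}$. A solution with bounded $f$ has a locally H\"older continuous
gradient, with bounds in terms of $\|f\|_\infty$ and its $W^{1,p}$ norm
(\cite{dibe83}, \cite{tolk84}). By odd reflection this holds up to a flat piece
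of the boundary, and up to an edge where two flat pieces meet at a right angle.

Let $\Omega_0$ be a bounded open set. A \emph{wall} is an open $(N-1)$-cube
$\Gamma\subset\{x_N=0\}$, in some orthonormal coordinates
$x=(x',x_N)=(x_1,x'',x_N)$ parallel to its edges, whose closure has a neighborhood
$V$ with $V\cap\Omega_0=V\setminus\{x_N=0\}$. Given finitely many walls with
disjoint closures, let $\Omega_\ep$ be the open set obtained by adding to
$\Omega_0$ the points of each wall with $x_1/\ep\in(\frac12,1)+\Z$. We write
$E_\ep$ and $G_\ep$ for $E_{\Omega_\ep}$ and $G_{\Omega_\ep}$, including $\ep=0$.
For bounded $f$ the fluxes of $u=G_0f$ on the two sides of a wall are
\[
\alpha_f(x')=\ph(\partial_Nu(x',0+)),\qquad\beta_f(x')=\ph(-\partial_Nu(x',0-)).
\]

\begin{theo}\label{hom}
Let $\ep\to0$ along a sequence, and let $f_\ep$ be bounded in $L^\infty$ and
converge weakly to $f$. Then
\[
\frac{E_\ep(f_\ep)-E_0(f_\ep)}{\ep}\longrightarrow
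\sum_\Gamma\int_\Gamma W(\alpha_f,\beta_f)\,dx'.
\]
\end{theo}

\begin{proof}
The functions $u_\ep=G_0f_\ep$ converge to $G_0f$ in $C^1$ on each side of each
wall, up to the wall. Write a competitor for $E_\ep(f_\ep)$ as $u_\ep+w$ and
integrate by parts on both sides of the walls. This gives
\begin{equation}\label{diff}
E_\ep(f_\ep)-E_0(f_\ep)=\max_w\Big(p\sum_\Gamma\int_\Gamma
(\alpha_{f_\ep}+\beta_{f_\ep})w-\int B(\nabla u_\ep,\nabla w)\Big),
\end{equation}
where $w\in W^{1,p}_0(\Omega_\ep)$. We fix $L\ge2$ and a small $\delta>0$. We write
$o_\delta$ for a quantity whose upper limit in absolute value as $\ep\to0$ tends
to $0$ with $\delta$. For bounded $\xi,\xi'$ there is a modulus of continuity
$\omega$ with
\begin{equation}\label{freeze}
|B(\xi,\zeta)-B(\xi',\zeta)|\le\omega(|\xi-\xi'|)(1+|\zeta|^p).
\end{equation}

We prove the upper bound first. Let $w$ be the maximizer in \eqref{diff}. For
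each wall take a slightly larger cube $\Gamma'$ and the layer
$\Pi=\Gamma'\times(-L\ep,L\ep)$. Since $w$ vanishes on half of each period, the
rescaled trace and Poincar\'e inequalities give
$\int_\Gamma|w|\le C\int_\Pi|\nabla w|$ and
$\int_\Pi|w|^p\le C\ep^p\int_\Pi|\nabla w|^p$. As \eqref{diff} is non-negative and
$B\ge c|\nabla w|^p-C$ on the layers, we obtain
\begin{equation}\label{apriori}
\int_\Pi|\nabla w|^p\le C\ep,\qquad\int_\Gamma|w|\le C\ep,\qquad
\int_\Pi|w|^p\le C\ep^{p+1}.
\end{equation}
Take finitely many smooth $\chi_k(x')\ge0$ with $\sum\chi_k\le1$ and
$\sum\chi_k=1$ on $\Gamma$, each supported within distance $\delta$ of a point of
$\Gamma$. Let $\alpha_k,\beta_k$ be the values of $\alpha_f,\beta_f$ at that point,
and $\xi_k$ the corresponding piecewise constant normal field. Discard $B$ outside
the layers. By \eqref{freeze} and \eqref{apriori}, the contribution of $\Gamma$ to
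\eqref{diff} is at most
\begin{equation}\label{local}
\sum_k\Big(p(\alpha_k+\beta_k)\int_{x_N=0}\chi_kw
-\int_\Pi\chi_kB(\xi_k,\nabla w)\Big)+\ep\,o_\delta.
\end{equation}
Fix $k$, put $m_k=\int\chi_k\,dx'>0$, and define $\tilde w\in\mathcal W_L$ by
\[
\tilde w(y)=\frac1{m_k}\sum_{j\in\Z}\int(\chi_kw)(\ep(y_1+j),x'',\ep y_2)\,dx''.
\]
(There is no integral when $N=2$.) Its mean on $y_2=0$ is
$(\ep m_k)^{-1}\int_{x_N=0}\chi_kw$. For fixed $y$, the weights
$(\ep/m_k)\chi_k\,dx''$ in this sum have total mass tending to $1$ uniformly. Let
$\zeta(y)$ be the average of $(\partial_1w,\partial_Nw)$ with these weights. By
\eqref{apriori} and Jensen's inequality, $\zeta$ is bounded in $L^p(Y_L)$ and
$\nabla\tilde w-\zeta\to0$ in $L^p(Y_L)$. Dropping the derivatives in $x''$ does
not increase $B(\xi_k,\nabla w)$, so Jensen's inequality also gives
\[
\frac1{\ep m_k}\int_\Pi\chi_kB(\xi_k,\nabla w)\ge
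\int_{Y_L}B(\xi_k,\nabla\tilde w)-o(1).
\]
Thus the $k$-th term of \eqref{local} is at most
$\ep m_k(W_L(\alpha_k,\beta_k)+o(1))$. Letting $\ep\to0$, $\delta\to0$ and
$L\to\infty$ in this order proves the upper bound.

For the lower bound, divide $\Gamma$ into cubes of diameter less than $\delta$.
Take smooth $0\le\chi_k\le1$ supported inside them with
$\int_\Gamma(1-\sum\chi_k)<\delta$, and define $\alpha_k,\beta_k,\xi_k,m_k$ as
before. Let $w_k$ be given by Lemma~\ref{decay} and homogeneity for
$(\alpha_k,\beta_k)$, and extend it by constants. Near $\Gamma$ we use in
\eqref{diff} the function
\[
w=\ep\,\vartheta(x_N)\sum_k\chi_k(x')\,w_k(x_1/\ep,x_N/\ep),
\]
where $\vartheta$ is a fixed cut-off function with small support, equal to $1$
near $0$. Outside $\Pi$ we have $\nabla w=O(\ep)$, so $B=o(\ep)$ there by
\eqref{B}. Inside $\Pi$ the terms containing $\nabla\chi_k$ contribute $o(\ep)$,
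and $B(\xi_k,\chi_k\nabla w_k)\le\chi_kB(\xi_k,\nabla w_k)$ by convexity. By
\eqref{freeze} and periodicity, the contribution of $\Gamma$ is at least
\[
\ep\sum_km_k\big(W_L(\alpha_k,\beta_k)-C\theta^L\big)-\ep\,o_\delta,
\]
with $C$ independent of $L$. The same three limits finish the proof.
\end{proof}

\section{Index dependence}

On a bounded connected open set the first eigenvalue $\lambda_1$ is simple, with a
bounded positive eigenfunction (\cite{lind90}). Its inner normal derivative is
positive on flat pieces of the boundary (\cite{vazq84}).

\begin{lemm}\label{chamber}
Let $N\ge2$. For a planar directed graph on $\{1,\dots,\nu\}$, loops allowed, there
are disjoint bounded connected open sets $O_1,\dots,O_\nu\subset\R^N$ with the same
first eigenvalue $\Lambda$, and disjoint balls, one for each arc, with the following
property. In the ball of the arc $(i,j)$, and in orthonormal coordinates centered
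there, $\bigcup O_l$ consists of $\{x_N>0\}\subset O_i$ and
$\{x_N<0,\ x_1>0\}\subset O_j$.
\end{lemm}

\begin{proof}
Draw the graph with polygonal arcs in a plane in $\R^N$. We may assume that the
closed balls of radius $3$ about the vertices are disjoint and meet the arcs only
in initial and final radial segments. Cut each arc at a point outside these balls.
Thicken the half arcs to thin disjoint connected open sets, which are cones inside
the balls and have the prescribed form near the cuts. For $1\le t\le2$ let $O_i(t)$
be the union of the open ball of radius $t$ about the vertex $i$ and the thickened
half arcs at $i$.

Radial bi-Lipschitz maps show that $\lambda_1(O_i(t))$ is continuous in $t$. Let
$\Lambda$ be the first eigenvalue of a ball of radius $2$, so that
$\lambda_1(O_i(2))\le\Lambda$. As the thickness tends to $0$, any weak limit of
normalized first eigenfunctions of $O_i(1)$ vanishes almost everywhere outside the
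unit ball, and so belongs to $W_0^{1,p}$ of that ball. Hence
$\lambda_1(O_i(1))>\Lambda$ for small thickness. Now choose $t$ for each $i$ by the
intermediate value theorem.
\end{proof}

Given a network function $Q$, we add a loop at each vertex of its graph, apply
Lemma~\ref{chamber}, and put $\Omega_0=\bigcup O_i$. Let $\psi_i$ be the positive
first eigenfunction of $O_i$ with $\|\psi_i\|_p=1$. For $\tau\in\Sp$ put
$f_\tau=\sum\tau_i\ph(\psi_i)$, so that $\|f_\tau\|_{p'}=1$ and
$\int f_\tau\psi_i=\tau_i$. H\"older's inequality and simplicity show that
\begin{equation}\label{top}
E_0(f)\le E_*:=(p-1)\Lambda^{1-p'}\quad\text{if }\|f\|_{p'}\le1,
\end{equation}
with equality exactly for the $f_\tau$.

\begin{lemm}\label{walls}
For any $\delta>0$ one can choose one wall for each arc and loop, and constants
$\rho>0$ and $v$, so that
\[
\widetilde Q(\tau):=\sum_\Gamma\int_\Gamma W(\alpha_{f_\tau},\beta_{f_\tau})\,dx'
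\]
satisfies $|\rho^{-1}\widetilde Q-v-Q|<\delta$ on $\Sp$.
\end{lemm}

\begin{proof}
We have $G_0f_\tau=\sum\ph^{-1}(\tau_i/\Lambda)\psi_i$. So on the part
$\{x_N=0,\ x_1>0\}$ of the ball of an arc $(i,j)$, the fluxes are $h^+\tau_i$ and
$h^-\tau_j$, with positive continuous functions $h^\pm$ independent of $\tau$. At
the center $h^+$ has a positive limit. On the other hand $h^-$ tends to $0$, because
on the lower side the eigenfunction is $C^1$ up to the edge and vanishes on both
faces. Choose a point where $\delta'=h^-/h^+$ is small, and give it the weight
$m=c_{ij}/(c_*\delta'(h^+)^{p'})$. By Lemma~\ref{deriv},
\[
m\,W(h^+\tau_i,h^-\tau_j)=\frac{c_{ij}W(1,0)}{c_*\delta'}|\tau_i|^{p'}
+c_{ij}\ph^{-1}(\tau_i)\tau_j+o(1)
\]
uniformly on $\Sp$ as $\delta'\to0$. Fix these points so that the errors add up to
less than $\delta/2$.

For the loop at $i$ choose any point of $\{x_N=0,\ x_1>0\}$ in its ball. With
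weight $m$ it contributes $mW(h^+,h^-)|\tau_i|^{p'}$, which is an arbitrary positive
multiple of $|\tau_i|^{p'}$. So for large $v$ we can make the total coefficient of
$|\tau_i|^{p'}$ equal to $v+v_i$ for every $i$. Finally, take as walls the cubes of
area $\rho m$ centered at the chosen points, with $\rho$ small.
\end{proof}

We pass between $E_\Omega$ and the sublevel sets
$S_\Omega(\lambda)=\{u\in M\mid R(u)\le\lambda\}$ by inverse iteration (cf.\
\cite{hy-li16}). Put $e(\lambda)=(p-1)\lambda^{1-p'}$, a decreasing function, and
define $T\colon M\to M$ by $Tu=G_\Omega\ph(u)/\|G_\Omega\ph(u)\|_p$. This map is odd,
and continuous from the $L^p$ norm to the $W^{1,p}_0$ norm.

\begin{lemm}\label{iter}
\begin{enumerate}
\item If $0<\|f\|_{p'}\le1$, then $e(R(G_\Omega f))\ge E_\Omega(f)$.
\item If $u\in M$, then $E_\Omega(\ph(u))\ge e(R(u))$ and $R(Tu)\le R(u)$. Both
inequalities are strict unless $u$ is an eigenfunction.
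\item There is $l=l(p,N)$ such that $T^l(S_\Omega(\lambda))$ is bounded in
$L^\infty$ in terms of $p$, $N$ and upper bounds for $\lambda$ and $|\Omega|$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $w=G_\Omega f$ we have
\begin{equation}\label{norm}
E_\Omega(f)/(p-1)=\|\nabla w\|_p^p=\int fw\le\|w\|_p,
\end{equation}
which gives (1). Maximizing over the multiples of $u$ gives
$E_\Omega(\ph(u))\ge e(R(u))$, with equality only if $G_\Omega\ph(u)$ is a multiple
of $u$. Together with (1) this proves (2).

For (3), let $w=G_\Omega\ph(u)$ and fix $\kappa>1$ with
$W^{1,p}_0\subset L^{\kappa p}$. Testing the equation with truncations of
$|w|^{s-p}w$ gives $\|w\|_{\kappa s}\le C\|u\|_s$ for $s\ge p$. For large $s$ the
standard sup estimate gives $\|w\|_\infty\le C\|u\|_s$. These constants depend only
on $p,N,s$ and a bound for $|\Omega|$. Since $\|w\|_p\ge\lambda^{1-p'}$ by
\eqref{norm} and (2), finitely many steps lead from $L^p$ to $L^\infty$.
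\end{proof}

\begin{theo}\label{real}
Let $p\ne2$ and $N\ge2$, and let $X_1\to\dots\to X_s$ be odd maps of
$\Z/2$-manifolds. Then there are a bounded connected open set $\Omega\subset\R^N$
with smooth boundary, an integer $m$, and non-empty open intervals $I_1<\dots<I_s$
such that for $\lambda\in I_j$ there are odd maps
\[
\Sigma^mX_j\to S_\Omega(\lambda)\to\Sigma^mX_j.
\]
\end{theo}

\begin{proof}
By Theorem~\ref{net} and Lemma~\ref{walls} we can choose $\Omega_0$ and walls so that
$\widetilde Q$ represents $(\Sigma^mX_1,\dots,\Sigma^mX_s)$. Let $t_j$ and $\sigma$ be
as in \eqref{rep} for $\widetilde Q$, with $2\sigma<t_j-t_{j+1}$. The set
$\Omega_\ep$ is connected for small $\ep$ because the graph is. Define $\lambda(t)$ by
$e(\lambda(t))=E_*+\ep t$.

By Theorem~\ref{hom} and the compactness of $\Sp$, the quotient
$(E_\ep(f_\tau)-E_*)/\ep$ converges to $\widetilde Q(\tau)$ uniformly. So for small
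$\ep$,
\begin{equation}\label{in}
E_\ep(f_\tau)>E_*+\ep(t_j+\sigma/2)\quad\text{whenever }
\widetilde Q(\tau)\ge t_j+\sigma.
\end{equation}

Next let $u\in S_{\Omega_\ep}(\lambda(t_j-\sigma/2))$ and $f=\ph(T^lu)$. By
Lemma~\ref{iter},
\begin{equation}\label{out}
\|f\|_{p'}=1,\qquad\|f\|_\infty\le C,\qquad E_\ep(f)\ge E_*+\ep(t_j-\sigma/2),
\end{equation}
with $C$ independent of $\ep$. Put $\tau(f)=(\int f\psi_i)_i$. We claim that for
small $\ep$, \eqref{out} implies that $\tau(f)\ne0$ and that its radial projection to
$\Sp$ lies in $\{\widetilde Q\ge t_j-\sigma\}$. If not, there are counterexamples
$f_\ep$ with $\ep\to0$ which converge weakly to some $f$. Theorem~\ref{hom} gives
$E_\ep(f_\ep)-E_0(f_\ep)=O(\ep)$, so $E_0(f)=\lim E_0(f_\ep)\ge E_*$. By \eqref{top},
$f=f_\tau$ for some $\tau\in\Sp$, and $\tau(f_\ep)\to\tau$. Using Theorem~\ref{hom}
and \eqref{top} again,
\[
\widetilde Q(\tau)=\lim\frac{E_\ep(f_\ep)-E_0(f_\ep)}\ep\ge t_j-\sigma/2.
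\]
This contradicts the choice of $f_\ep$. So for small $\ep$, which we now fix,
\eqref{rep} gives odd maps $S_{\Omega_\ep}(\lambda(t_j-\sigma/2))\to\Sigma^mX_j$.

Exhaust $\Omega_\ep$ by an increasing sequence of connected open sets $\Omega$ with
smooth boundary. The maps just constructed restrict to
$S_\Omega(\lambda(t_j-\sigma/2))$. The numbers $E_\Omega(f_\tau)$ increase to
$E_\ep(f_\tau)$, uniformly in $\tau$ by Dini's theorem. So \eqref{in} holds with
$E_\Omega$ in place of $E_\ep$ for some such $\Omega$. By Lemma~\ref{iter} (1), the
odd map $\tau\mapsto G_\Omega f_\tau/\|G_\Omega f_\tau\|_p$ then sends
$\{\widetilde Q\ge t_j+\sigma\}$ into $S_\Omega(\lambda(t_j+\sigma/2))$. The theorem
follows with $I_j=(\lambda(t_j+\sigma/2),\lambda(t_j-\sigma/2))$.
\end{proof}

For this $\Omega$ and each of the three indices $\iota$, monotonicity gives
\begin{equation}\label{count}
\lambda_k^\iota\le\inf I_j\ \text{ if }k\le\iota(\Sigma^mX_j),\qquad
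\lambda_k^\iota\ge\sup I_j\ \text{ if }k>\iota(\Sigma^mX_j).
\end{equation}
This remains true if non-compact symmetric sets are admitted in the minimax formula,
as some authors prefer.

\begin{theo}\label{main}
Let $p\ne2$, $N\ge2$ and $d\ge0$. There are smooth bounded domains
$\Omega,\Omega'\subset\R^N$ and integers $k,k'$ such that
\[
\lambda^{\gen}_{k+d}(\Omega)<\lambda^{\ind}_k(\Omega)\qquad\text{and}\qquad
\lambda^{\ind}_{k'+d}(\Omega')<\lambda^{\cog}_{k'}(\Omega').
\]
\end{theo}

\begin{proof}
Take a closed $\Z/2$-manifold $X$ with gap $d+1$. For $d=0$ it is $S(16\gamma)$ over
$\R P^9$ by Lemma~\ref{ko}, and for larger $d$ it is provided by Lemma~\ref{lens}.
Apply Theorem~\ref{real} to $X$ with $s=1$, and put $k=\ind\Sigma^mX+1$. Then
$k+d\le\gen\Sigma^mX$, and \eqref{count} gives the first inequality. The second
follows in the same way from the manifold $X'$ of Lemma~\ref{dual}, with
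$k'=\cog\Sigma^mX'+1$.
\end{proof}

\begin{coro}
Any two given sequences among $\lambda_k^{\gen}$, $\lambda_k^{\ind}$,
$\lambda_k^{\cog}$ agree on all smooth bounded domains in $\R^N$ if and only if $p=2$
or $N=1$.
\end{coro}

\begin{proof}
Necessity is Theorem~\ref{main} with $d=0$. Sufficiency is known. For $p=2$ all three
sequences list the eigenvalues with multiplicity. On an interval the eigenvalues
$\mu_1<\mu_2<\cdots$ are simple and the $k$-th eigenfunction has $k$ nodal intervals
(\cite{de-el-ma89}). The nodal pieces give $\lambda_k^{\cog}\le\mu_k$. Simplicity and
the multiplicity theorem (\cite{szul88}) make $\lambda_k^{\gen}$ strictly increasing,
so $\lambda_k^{\gen}\ge\mu_k$.
\end{proof}

\section{Eigenvalues missed by minimax}

A sublevel set can change while its indices stay bounded. We use this to find further
eigenvalues. For $j\ge1$ let $L_j=S(\C^2)/(\Z/2^{j-1})$, with the involution induced
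by a primitive $2^j$-th root of unity. Squaring the coordinates and normalizing gives
odd maps $L_{j+1}\to L_j$. Since $L_j$ is connected and $L_1=S^3$,
\begin{equation}\label{24}
m+2\le\cog\Sigma^mL_j\le\gen\Sigma^mL_j\le m+4.
\end{equation}

\begin{lemm}\label{chain}
There is no odd map $\Sigma^mL_j\to\Sigma^mL_{j+1}$.
\end{lemm}

\begin{proof}
After suspending we may assume that $m$ is even and positive. Let $\eta$ be the real
line bundle over $Z_j=\Sigma^mL_j/\pm$ associated with the double covering, and
$c=c_1(\eta\otimes\C)$. The quotient $Z_j/\R P^{m-1}$ is the Thom space of $m\eta$
over $L_j/\pm$, and its Thom class pulls back to the Euler class $c^{m/2}$. Hence
\[
H^{m+2}(Z_j;\Z)\cong H^2(L_j/\pm;\Z)\cong\Z/2^j,
\]
and $c^{m/2+1}$ corresponds to the restriction of $c$, which is the element of order
$2$. So $c^{m/2+1}$ is divisible by $2^j$ on $Z_{j+1}$ but not on $Z_j$. An odd map
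would pull the former class back to the latter.
\end{proof}

\begin{theo}\label{main2}
Let $p\ne2$, $N\ge2$ and $d\ge1$. Some smooth bounded domain in $\R^N$ has at least $d$
eigenvalues which belong to none of the sequences $\lambda_k^{\gen}$,
$\lambda_k^{\ind}$, $\lambda_k^{\cog}$.
\end{theo}

\begin{proof}
We first note that if $[\lambda,\lambda']$ contains no eigenvalue, then there is an odd
map $S_\Omega(\lambda')\to S_\Omega(\lambda)$. Indeed, $S_\Omega(\lambda')$ is compact
in $L^p$, so $T(S_\Omega(\lambda'))$ is compact in $W^{1,p}_0$, and $T$ maps it into
itself. On its part where $R\ge\lambda$, the function $R-R\circ T$ has a positive lower
bound by Lemma~\ref{iter} (2). So an iterate of $T$ is the required map.

Apply Theorem~\ref{real} to $L_s\to\dots\to L_1$ with $s=d+7$, and choose $a_j<b_j$ in
$I_j$. By Lemma~\ref{chain} there is no odd map $S_\Omega(a_{j+1})\to S_\Omega(b_j)$.
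So each of the $d+6$ disjoint intervals $[b_j,a_{j+1}]$ contains an eigenvalue. By
\eqref{count} and \eqref{24}, $\lambda_k^\iota$ can lie in one of these intervals only
if $k=m+3$ or $m+4$. The three sequences therefore account for at most six of these
eigenvalues.
\end{proof}

Our domains are far from convex, and we have no useful bound on $k$ in
Theorem~\ref{main}. We do not know whether the three sequences agree on convex domains,
or for $k=3$. The chain $\{L_j\}$ is infinite, so it is also natural to ask whether a
single domain can realize all of it. Such a domain would have infinitely many
eigenvalues in a bounded interval.

\end{document}
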